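\documentclass[oneside]{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb, amsmath, array, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{Q}{Question}
\newtheorem{COR}{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathrm H}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[]{Counting Irreducible Components of Spaces of Holomorphic Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 3$ we show that the number of irreducible components
of the space of codimension one foliations of large degree $d$ on
$\PP^n$ lies between $\exp(c\,d^n)$ and $\exp(C d^n)$, where $c$ and
$C$ are positive constants depending on $n$. The lower bound comes
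from a stability theorem which attaches a generically reduced
component to every $n$-uniform hypergraph.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and Statement of Results}

The codimension one singular holomorphic foliations of degree $d$ on
the complex projective space $\PP^n$ form a quasi-projective scheme
$\mathscr F(n,d)$. For $n=2$ it is open in a projective space. For
$n\ge3$ the integrability condition breaks it into irreducible
components, and the problem of describing them goes back to
Jouanolou. This article is about their number, which we denote by
$N(n,d)$.

\subsection{Known Results}

For every $n\ge3$ one has $N(n,0)=1$ and $N(n,1)=2$ by
\cite{Jouanolou}, and $N(n,2)=6$ by the theorem of Cerveau and Lins
Neto \cite{CL}. In degree three, da Costa, Lizarbe and Pereira
\cite{CLP} found exactly $18$ components whose generic element has no
rational first integral, and at least $6$ others, again for every
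$n\ge 3$.

In arbitrary degree, components are obtained by proving that some
family is stable under deformations. This has been done for pencils
\cite{GML}, for logarithmic forms \cite{Omegar,CGM}, for several kinds
of pull-backs \cite{CLE,GMQV,MP}, and for foliations attached to Lie
algebras of vector fields \cite{CCGL,CP}. The rational and logarithmic
components are indexed by the partitions of $d+2$ with at least two
parts, so that
\[
N(n,d)\ \ge\ \exp(c\sqrt d\,)
\]
for some $c>0$. We know of no lower bound of a higher order of growth
in the literature. In the opposite direction, B\'ezout's theorem gives
$N(n,d)\le \exp(C d^n)$, with $C$ depending on $n$.

\subsection{Motivation: the Size of the Classification}

The distance between these two estimates leaves open a basic point
about Jouanolou's problem.

\begin{Q}\label{Q:1}
How fast does $N(n,d)$ grow with $d$?
\end{Q}

The lists in low degree do not depend on $n$, and neither does the
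list of logarithmic components. One might therefore hope that the
problem can be solved on $\PP^3$, or at least in some fixed dimension.

\begin{Q}\label{Q:2}
Is there an $n_0$ such that $N(n,d)=N(n_0,d)$ for all $n\ge n_0$ and
all $d$?
\end{Q}

We answer both questions with the method that Cukierman and Pereira
\cite{CP} introduced for foliations with split tangent sheaf. They
consider integrable forms $\omega$ such that
\begin{equation}\label{E:good}
\mathrm{codim}\ \mathrm{sing}(d\omega)\ge3 .
\end{equation}
On the complement $U$ of $\mathrm{sing}(d\omega)$, a first order
deformation of $\omega$ comes locally from a deformation of the data
defining $\omega$. The local solutions can be glued because
$\HH^1(U,\OO)=0$, and the result extends by Hartogs' theorem. Hence
the map from data to foliations has surjective differential, and its
image is dense in a component. In \cite{CP} the data are vector
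fields. Here they will be a double cover of $\PP^n$ and a
configuration of divisors on it.

\subsection{Basic Definitions}

Let $S=\bigoplus S_j=\C[x_0,\ldots,x_n]$. We regard elements of
$\HH^0(\PP^n,\Omega^1_{\PP^n}(d+2))$ as $1$-forms on $\C^{n+1}$ with
coefficients in $S_{d+1}$ which vanish on the radial vector field. The
{\bf space of foliations} is the subscheme
\[
\mathscr F(n,d)=\{[\omega]\ |\ \omega\wedge d\omega=0,\
\mathrm{codim}\ \mathrm{sing}(\omega)\ge2\}
\]
of $\PP\HH^0(\PP^n,\Omega^1_{\PP^n}(d+2))$, where $\mathrm{sing}$
denotes the zero set. The Zariski tangent space at $\omega$ of the
cone over it is
\[
T_\omega=\{\eta\in \HH^0(\PP^n,\Omega^1_{\PP^n}(d+2))\ |\
\omega\wedge d\eta+\eta\wedge d\omega=0\}.
\]

An {\bf $n$-uniform hypergraph} on $r$ vertices is a set $\Sigma$ of
subsets of $\{1,\ldots,r\}$, each having $n$ elements. Two hypergraphs
are {\bf isomorphic} if they differ by a permutation of the vertices.

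\subsection{Main Results}

The answer to Question \ref{Q:1} is that B\'ezout's bound is sharp, up
to the constant in the exponent.

\begin{THM}\label{T:growth}
Let $n\ge3$, and suppose that
$r=\left\lfloor\frac{d-2n-9}{4n+14}\right\rfloor$ is at least $n+1$.
Then
\[
\frac{1}{r!}\,2^{\binom rn}\ \le\ N(n,d)\ \le\
2^{(d+1)\binom{n+d+1}{n-1}} .
\]
In particular there are constants $c_n,C_n>0$ such that
$c_nd^n\le\log N(n,d)\le C_nd^n$ for all large $d$.
\end{THM}

Since the exponent depends on $n$, the answer to Question \ref{Q:2} is
negative.

\begin{COR}\label{C:dim}
For every $n\ge3$ the ratio $N(n+1,d)/N(n,d)$ tends to infinity with
$d$.
\end{COR}

The lower bound follows from a stability theorem.

\begin{THM}\label{T:stable}
Let $n\ge3$ and $\mu\ge r\ge n+1$ be integers and put $m=r+\mu$. Let
$e_1,e_2>m$ be integers and put
\[
d=(2n+3)m+2(e_1+e_2)-2 .
\]
To every $n$-uniform hypergraph $\Sigma$ on $r$ vertices there
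corresponds a unirational and generically reduced irreducible
component $\mathcal C_\Sigma$ of $\mathscr F(n,d)$. Moreover
$\mathcal C_\Sigma=\mathcal C_{\Sigma'}$ if and only if $\Sigma$ and
$\Sigma'$ are isomorphic.
\end{THM}

These components are neither logarithmic nor made of pull-backs from
surfaces.

\begin{THM}\label{T:type}
A very general element of $\mathcal C_\Sigma$ is defined by a closed
logarithmic $1$-form on a double cover of $\PP^n$. It is not defined by
a closed rational $1$-form on $\PP^n$, and it is not the pull-back of a
foliation on a surface under a dominant rational map.
\end{THM}

\subsection{New Irreducible Components}

A generic element of $\mathcal C_\Sigma$ is given by a closed form
$\omega/(\sqrt w\,P)$, where $w$ and $P$ are polynomials and $w$ has
degree $2m$. Table \ref{table} lists the irreducible factors of $P$.
Each of them splits on the double cover $z^2=w$ into the divisor
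indicated and its conjugate, which carries the opposite residue.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
{\bf Factor} & {\bf Degree} & {\bf Divisor} & {\bf Residue}\\
\hline\hline
$f_1,\ldots,f_r$ & $1$ & $D_1,\ldots,D_r$ & $\lambda_3+\lambda_4$\\ \hline
$f_0$ & $\mu$ & $D_0$ & $\lambda_3+\lambda_4$\\ \hline
$f_\infty$ & $m$ & $D_\infty$ & $-(n-1)(\lambda_3+\lambda_4)$\\ \hline
$P_1,\ P_2$ & $2e_1,\ 2e_2$ & $E_1,\ E_2$ & $\lambda_1,\ \lambda_2$\\ \hline
$P_3,\ P_4$ & $nm$ & $E_3,\ E_4$ & $\lambda_3,\ \lambda_4$\\ \hline
\end{tabular}
\medskip
\caption{Poles of a generic element of $\mathcal C_\Sigma$}\label{table}
\end{table}

The hyperplanes $f_1,\ldots,f_r$ meet, $n$ at a time, in $\binom rn$
points. The hypergraph $\Sigma$ records which of these points lie on
$\{f_0=0\}$. Any pattern of incidences can be realized, and we will
see that a small deformation of the foliation cannot alter it.

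\section{Preliminaries}

\subsection{Removing a Subset of Codimension Three}

Let $n\ge 3$ and let $U\subset\PP^n$ be a Zariski open set whose
complement has codimension at least three. The local cohomology of a
line bundle with support in $\PP^n-U$ vanishes in degrees less than
three \cite[Theorem 3.8]{LC}. Therefore
\begin{equation}\label{E:van}
\HH^0(U,\OO(j))=S_j\quad\text{and}\quad \HH^1(U,\OO(j))=0
\qquad\text{for all } j\in\mathbb Z .
\end{equation}

\subsection{Bertini's Theorems}

We use them in the following form, see \cite{Bertini}. Let $M$ be a
finite dimensional space of sections which generates a vector bundle
on a smooth irreducible variety.
\begin{enumerate}
\item[(B1)] A general element of $M$ is transverse to any given smooth
locally closed subvariety of the total space of the bundle.
\item[(B2)] If the bundle has rank one and the map defined by $M$ has
image of dimension at least two, then the zero divisor of a general
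element of $M$ is irreducible.
\end{enumerate}

\subsection{Double Covers}\label{S:double}

Let $w\in S_{2m}$ be square-free and let $\pi:X\to\PP^n$ be the double
cover with graded ring $\widetilde S=S[z]/(z^2-w)$, where $\deg z=m$.
We write $R=\{z=0\}$ for the ramification divisor and
$X_U=\pi^{-1}(U)$. A bar denotes the action of the involution
$z\mapsto -z$. In local computations we trivialize $\OO(1)$ and treat
$z$ and $w$ as functions.

Since $\pi_*\OO_X=\OO\oplus\OO(-m)$, for $U$ as in (\ref{E:van}) we
have
\begin{equation}\label{E:van2}
\HH^0(X_U,\OO(j))=\widetilde S_j\quad\text{and}\quad
\HH^1(X_U,\OO(j))=0 .
\end{equation}
Over a smooth point of $\{w=0\}$, an invariant holomorphic $1$-form
descends to $\PP^n$. An anti-invariant closed holomorphic $1$-form can
be written there as $d(zy)$, where $y$ is a germ of holomorphic
function on $\PP^n$.

\subsection{Irrational Crossings}\label{S:irr}

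Suppose that a closed logarithmic form $\alpha$ has two smooth polar
components crossing transversely at a point, and no other. Its
holomorphic part can be absorbed in one of the local equations. So
there are local coordinates $(\xi_1,\xi_2,t)$ in which
\[
\alpha=\rho_1\frac{d\xi_1}{\xi_1}+\rho_2\frac{d\xi_2}{\xi_2}.
\]
The vector field
$v=\rho_2\xi_1\partial_{\xi_1}-\rho_1\xi_2\partial_{\xi_2}$ satisfies
$\alpha(v)=0$ and
\begin{equation}\label{E:weights}
v(\xi^\nu)=c_\nu\,\xi^\nu,\qquad c_\nu=\rho_2\nu_1-\rho_1\nu_2,\qquad
\nu\in\mathbb Z^2 .
\end{equation}
If $\rho_1/\rho_2\notin\mathbb Q$ then $c_\nu\neq0$ for $\nu\ne0$. As
is well known, the foliation then has no non-constant meromorphic first
integral.

\section{Foliations Associated to Hypergraphs}

From now on $n,r,\mu,m,e_1,e_2,d$ and $\Sigma$ are as in Theorem
\ref{T:stable}.

\subsection{The Space of Parameters}

Let $f_1,\ldots,f_r$ be linear forms, any $n+1$ of them independent.
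For $J\subset\{1,\ldots,r\}$ with $n$ elements, let $p_J$ be the common
zero of the $f_j$, $j\in J$. The product of the remaining $r-n$ forms
vanishes at all these points except $p_J$; these are the interpolation
polynomials of Chung and Yao \cite{CY}. Hence the points $p_J$ impose
independent conditions on $S_\mu$.

Let $\mathcal B_\Sigma$ be the space of tuples
$(f_0,\ldots,f_r,\tau_0,\ldots,\tau_r)$, where $f_1,\ldots,f_r$ are as
above, the $\tau_i$ are distinct complex numbers, and $f_0\in S_\mu$
satisfies
\begin{equation}\label{E:incidence}
f_0(p_J)=0\qquad\text{for every } J\in\Sigma .
\end{equation}
These equations define a vector bundle over an open subset of an affine
space. Thus $\mathcal B_\Sigma$ is smooth, irreducible and rational.

The products of $r-n+1$ of the forms $f_1,\ldots,f_r$ have the points
$p_J$ as their set of common zeros, and have degree less than $\mu$. By
(B1) and (B2), after replacing $\mathcal B_\Sigma$ by a dense open
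subset we may assume that $f_0$ is irreducible, that $f_0(p_J)\ne0$ for
$J\notin\Sigma$, and that the hypersurfaces $Z_i=\{f_i=0\}$,
$0\le i\le r$, have simple normal crossings away from the points $p_J$.
We put $f=f_0f_1\cdots f_r\in S_m$ and denote by $U_0$ the set of
points which lie on at most two of the $Z_i$. Its complement has
codimension three.

Let $T$ be a new variable. For $s\ge2$ define
\begin{equation}\label{E:M}
M_s=\{G\in S_m[T]\ |\ \deg_TG\le s,\ f_i \text{ divides } G(\tau_i)
\text{ for } 0\le i\le r\}.
\end{equation}
Let $\mathcal M_s\subset\OO(m)^{s+1}$ be the subsheaf defined by the
same conditions. Shrinking $\mathcal B_\Sigma$ again, we assume that
the linear equations defining $M_2$ and $M_{n-1}$ have constant rank.

\begin{lemma}\label{L:M}
\begin{enumerate}
\item On $U_0$ the sheaf $\mathcal M_s$ is locally free and generated
by $M_s$.
\item If $G\in M_{n-1}$ is general, then $G(\tau_0)/f_0$ does not
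vanish at any $p_J$ with $J\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point of $U_0\cap Z_i\cap Z_j$ a basis of $\mathcal M_s$ is
formed by $f_i(T-\tau_j)$, $f_j(T-\tau_i)$ and
$(T-\tau_i)(T-\tau_j)T^k$, $0\le k\le s-2$. Near a point lying on $Z_i$
alone we take $f_i$ and the $(T-\tau_i)T^k$, and elsewhere the powers
of $T$. Multiply these by the $f_l$ which do not vanish at the point,
and by a suitable power of a linear form which does not vanish there.
The results belong to $M_s$, which proves (1).

If $J\in\Sigma$ then $f_0=\sum_{j\in J}c_jf_j$ with $c_j\in S_{\mu-1}$.
Take a linear form $\ell$ with $\ell(p_J)\ne0$ and put
$F=\ell^n\prod f_i$, the product being over $i\in\{1,\ldots,r\}-J$.
Then
\[
G=F\ \sum_{j\in J}c_jf_j\prod_{k\in J-\{j\}}
\frac{T-\tau_k}{\tau_0-\tau_k}
\]
lies in $M_{n-1}$, and $G(\tau_0)/f_0=F$ does not vanish at $p_J$. This
proves (2).
\end{proof}

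The {\bf space of parameters} $\mathcal P_\Sigma$ is the vector bundle
over $\mathcal B_\Sigma$ whose fiber consists of the choices of
\begin{gather*}
Q=AT^2+2BT+C\in M_2,\qquad G_3,G_4\in M_{n-1},\\
a_k\in S_{e_k},\quad b_k\in S_{e_k-m}\quad (k=1,2),\qquad
\lambda\in\C^4 .
\end{gather*}

\subsection{The Closed Form}

Given a general parameter, put $w=B^2-AC$. We will see that $w$ is
square-free. Let $X$ be the double cover $z^2=w$. The rational function
$T=(z-B)/A$ on $X$ is a root of $Q$. Over the open set where
$(A,B,C)\ne0$ it identifies $X$ with the hypersurface $\{Q=0\}$ of
$\PP^n\times\PP^1$.

Put $f_\infty=A$, $Z_\infty=\{A=0\}$ and $\tau_\infty=\infty$. Then $X$
contains the divisors
\[
D_i=\{f_i=0,\ T=\tau_i\},\qquad i\in I=\{0,1,\ldots,r,\infty\}.
\]
We define
\[
\sigma_k=a_k+zb_k\quad(k=1,2),\qquad \sigma_k=G_k(T)\quad(k=3,4).
\]
For $k=1,2$ let $E_k$ be the divisor of $\sigma_k$. For $k=3,4$ let
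$E_k$ be the effective divisor such that
\[
\mathrm{div}(\sigma_k)=E_k+D_0+\cdots+D_r-(n-1)D_\infty .
\]
Then $E_k+\overline E_k$ is cut out by a polynomial $P_k\in S$, namely
$P_k=\sigma_k\overline\sigma_k$ for $k=1,2$ and
$P_k=A^{n-1}\sigma_k\overline\sigma_k/f$ for $k=3,4$. The $D_i$, the
$E_k$ and their conjugates will be called the {\bf polar divisors}.
Finally we set
\[
\alpha_k=d\log\frac{\sigma_k}{\overline\sigma_k},\qquad
\alpha=\sum_{k=1}^4\lambda_k\alpha_k,\qquad
P=AfP_1P_2P_3P_4,\qquad H=zP,\qquad \omega=H\alpha .
\]
The form $\alpha$ is closed and anti-invariant, with the residues given
in Table \ref{table}. The degree of $H$ is $d+2$.

\begin{prop}\label{P:generic}
For every parameter in a dense Zariski open subset of
$\mathcal P_\Sigma$, the polar divisors are irreducible and distinct,
and there is a Zariski open set $U\subset U_0$, with complement of
codimension at least three in $\PP^n$, with the following properties.
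\begin{enumerate}
\item[(a)] On $U$ we have $(A,B,C)\neq0$, and $\{w=0\}$ is a smooth
divisor. The $D_i$, $i\in I$, are pairwise disjoint in $X_U$.
\item[(b)] On $X_U-R$ the polar divisors are smooth and cross
transversely, and no three of them meet.
\item[(c)] If a point of $R\cap X_U$ lies on a polar divisor $D$, then
$D$ and $\overline D$ are the only polar divisors through it. Locally
$D=\{u+z=0\}$, where $u$ is a function on $U$ with $du\wedge dw\ne0$.
\item[(d)] Outside the polar divisors, the zeros of $\alpha$ in $X_U$
lie on $R$. At each of them $\alpha=d(zy)$ with $dy\wedge dw\ne0$.
\end{enumerate}
Let $\Delta$ be the sum of $R$, of $\mathrm{div}(b_1b_2)$, and of the
polar divisors other than $E_1,E_2,\overline E_1,\overline E_2$. Then,
in addition:
\begin{enumerate}
\item[(e)] $E_1\cap E_2$ has codimension two. At its points, outside a
subset of codimension at least two in $E_1\cap E_2$, the variety $X$ is
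smooth and $E_1,E_2,\Delta$ are smooth with normal crossings.
\end{enumerate}
\end{prop}

\begin{proof}
The conditions are constructible, so it suffices to verify each of them
for successive general choices of the parameters. Subsets of
codimension three are removed from $U$ as they appear.

We start with $Q$, and apply (B1) to $\mathcal M_2$ on each stratum of
$U_0$. Outside $Z_0\cup\cdots\cup Z_r$, the divisors of $A,B,C$ have
normal crossings and $\{w=0\}$ is singular only where $A=B=C=0$. Near a
point which lies on $Z_i$ alone, $0\le i\le r$, write
\[
Q=A(T-\tau_i)^2+2b(T-\tau_i)+cf_i,\qquad w=b^2-Acf_i .
\]
Here $A,b,c$ are the coordinates of $Q$ in a basis of $\mathcal M_2$,
so they cut $Z_i$ with normal crossings. At a general point of any
component of $Z_i\cap\{w=0\}$ we thus have $b=0$, $Ac\neq0$ and
$db\wedge dw\ne0$, and $D_i=\{z-b=0\}$ there. In the same way
$D_\infty=\{z+B=0\}$ and $dB\wedge dw\neq0$ at the general points of
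$Z_\infty\cap\{w=0\}$. At the general points of $Z_i\cap Z_j$, with
$i\neq j$ in $I$, the two hypersurfaces are transverse and $Q$ has the
distinct roots $\tau_i,\tau_j$, so that $w\ne0$. This proves (a), and
proves (b) and (c) as far as the $D_i$ and $\overline D_i$ are
concerned. The space $M_2$ contains $S_\mu\cdot(f/f_0)(T-\tau_0)T$, so
$A$ is irreducible by (B2). Hence all the $D_i$ are irreducible.

Let $\mathcal L=\OO_{X_U}(D_\infty)$ be the pull-back of
$\OO_{\PP^1}(1)$. For $s\ge1$, multiplication by $Q$ and restriction to
$X_U$ give an exact sequence
\begin{equation}\label{E:push}
0\longrightarrow\OO_U(-m)^{s-1}\longrightarrow\OO_U^{s+1}
\longrightarrow\pi_*\mathcal L^s\longrightarrow0,
\end{equation}
whose middle term consists of the polynomials of degree at most $s$ in
$T$. Put $\mathcal N_k=\mathcal L^{n-1}(m)\otimes\OO(-D_0-\cdots-D_r)$
for $k=3,4$, and $\mathcal N_k=\OO_{X_U}(e_k)$ for $k=1,2$. By
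(\ref{E:push}), $\mathcal M_{n-1}$ maps onto $\pi_*\mathcal N_k$ for
$k=3,4$. So in all four cases $E_k$ is the zero divisor of a general
element in a space of sections of $\mathcal N_k$ which generates
$\pi_*\mathcal N_k$. For $k=3,4$ this space contains the image of
$S_\mu\cdot(f/f_0)(T-\tau_0)$, and for $k=1,2$ it contains $S_{e_k}$.
Hence $E_k$ is irreducible by (B2).

On $X_U-R$ the pairs $(\sigma_k,\overline\sigma_k)$ generate
$\mathcal N_k\oplus\overline{\mathcal N}_k$. Applying (B1) on the
strata of the divisors already chosen, we get (b). Near $R$ trivialize
$\mathcal N_k$ and write $\sigma_k=u'+zu''$, with $u',u''$ functions on
$U$. Their values at a point are arbitrary. Thus $u'$ cuts $R$
transversely, and no component of the intersection lies in $\{u''=0\}$
or in a polar divisor already chosen. This gives (c), with $u=u'/u''$.

Since $e_1>m$, the $1$-jets of $\sigma_1$ and $\overline\sigma_1$ at a
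point of $X_U-R$ can be prescribed independently. The vanishing of
$\alpha$ at such a point, outside the polar divisors, is then a
condition of codimension $n$ on $(a_1,b_1)$. So for a general choice
there are finitely many zeros of this kind, and we remove their images
from $U$. On $R$, outside the polar divisors, $\alpha=d(zy)$, where
$y|_R$ is the sum of $2\lambda_1b_1/a_1$ and of terms which do not
involve $b_1$. By (B1) it has simple zeros for general $b_1$. This
proves (d).

For (e), choose $a_1$ and $a_2$ last. The divisor $\Delta$ is reduced
and does not depend on them. The divisor $E_k$ is a general member of
the base point free system on $X$ spanned by $S_{e_k}$ and $zb_k$. The
singular sets of $X$ and $\Delta$ have codimension at least two in $X$,
so (e) follows from (B1).
\end{proof}

Let $\mathcal P^\circ_\Sigma$ be a dense Zariski open set where the
Proposition holds, where $G_3$ satisfies Lemma \ref{L:M}(2), and where
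the numbers
\begin{equation}\label{E:res}
\pm\lambda_1,\ \pm\lambda_2,\ \pm\lambda_3,\ \pm\lambda_4,\
\pm(\lambda_3+\lambda_4),\ \pm(n-1)(\lambda_3+\lambda_4)
\end{equation}
are pairwise distinct. A parameter in $\mathcal P^\circ_\Sigma$ is {\bf
generic} if $\lambda_1,\ldots,\lambda_4$ are linearly independent over
$\mathbb Q$.

\subsection{The Singular Set of $d\omega$}

Each $H\alpha_k$ is invariant and holomorphic on $X_U$. It descends to
$U$ and extends to an element of
$\HH^0(\PP^n,\Omega^1_{\PP^n}(d+2))$. We obtain a morphism
\[
\Psi:\mathcal P^\circ_\Sigma\longrightarrow
\HH^0(\PP^n,\Omega^1_{\PP^n}(d+2)),\qquad p\mapsto\omega=H\alpha .
\]
Its values are integrable because $\alpha$ is closed.

\begin{prop}\label{P:kupka}
For $p\in\mathcal P^\circ_\Sigma$, the form $\omega=\Psi(p)$ defines a
point of $\mathscr F(n,d)$, and $d\omega$ has no zeros over $U$. In
particular $\omega$ satisfies {\rm(\ref{E:good})}.
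\end{prop}

\begin{proof}
By Euler's formula $d\omega$ can vanish only where $\omega$ does. At
such a point, the vanishing of $d\omega$ is not affected when $\omega$
is multiplied by a unit. By Proposition \ref{P:generic} the zeros of
$\omega$ in $U$ are of three kinds, each of codimension two.

At a crossing of two polar divisors outside $R$, the form $\omega$ is a
unit times $\rho_1\xi_2d\xi_1+\rho_2\xi_1d\xi_2$. Its differential is
nonzero provided that $\rho_1\ne\rho_2$. The numbers (\ref{E:res})
being distinct, equal residues occur only among $D_0,\ldots,D_r$ or
among their conjugates. These do not meet in $X_U$.

At a point as in (c), we have
$\alpha=\rho\, d\log\frac{u+z}{u-z}+d(zy)$ with $\rho\neq0$. Then
$\omega$ is a unit times
\[
z(u^2-w)\alpha=\rho\,(u\,dw-2w\,du)+(u^2-w)\left(\tfrac12y\,dw+w\,dy\right),
\]
whose differential at $u=w=0$ is $3\rho\,du\wedge dw$.

At a point as in (d), $\omega$ is a unit times
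$z\alpha=\frac12y\,dw+w\,dy$, whose differential is
$\frac12dw\wedge dy$.
\end{proof}

\section{Division Lemmata}

In this section we fix a generic parameter $p$, the form
$\omega=\Psi(p)$ and a tangent vector $\eta\in T_\omega$. The quotient
$\beta=\eta/H$ is an anti-invariant rational $1$-form on $X$. Since
$\alpha$ is closed, the condition $\eta\in T_\omega$ becomes
\begin{equation}\label{E:tangent}
\alpha\wedge d\beta=0 .
\end{equation}

We first divide $d\beta$ by $\alpha$. The plan of solving an equation
near a component of the singular set and then extending the solution is
classical for pencils and logarithmic foliations, see
\cite{GML,Omegar,CLlog}. The extension step below is an elementary case
of the Lefschetz principle for formal functions \cite{HM}.

\begin{lemma}\label{L:factor}
There is an invariant rational function $g$ on $X$, regular outside
$\{H=0\}$, such that $\beta-g\alpha$ is closed.
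\end{lemma}

\begin{proof}
We work along $E_1\cap E_2$. Four polar divisors pass through its
points on $R$, and to separate them we use a chart of a blow-up. Let
$Y$ be the spectrum of the graded ring
\[
\Lambda=\widetilde S[y_1,y_2]/(zy_1-\sigma_1,\ zy_2-\sigma_2),\qquad
\deg y_k=e_k-m>0 .
\]
Notice that $\Lambda[1/z]=\widetilde S[1/z]$, and that
$\alpha_k=d\log\big(y_k/(y_k-2b_k)\big)$ for $k=1,2$.

The subscheme $K=\{y_1=y_2=0\}$ has coordinate ring
$\widetilde S/(\sigma_1,\sigma_2)$, so it is the cone over
$E_1\cap E_2$. It is a complete intersection of dimension $n-1\ge2$.
Let $K^\circ\subset K-\{0\}$ be the preimage of the open set described
in Proposition \ref{P:generic}(e). It is smooth and its complement has
codimension at least two. Hence $K$ is normal.

Near any point of $K^\circ$ the space $Y$ is smooth, and there are
coordinates $(\xi_1,\xi_2,t_1,\ldots,t_{n-1})$, with $\xi_k$ a unit
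times $y_k$, such that
\[
\alpha=\lambda_1\frac{d\xi_1}{\xi_1}+\lambda_2\frac{d\xi_2}{\xi_2}
+\rho\frac{dt_1}{t_1},\qquad
H=\text{unit}\cdot\xi_1\xi_2t_1^\kappa .
\]
Indeed, outside $\Delta$ we take $\rho=\kappa=0$. On $R$ we take
$t_1=z$, $\rho=0$ and $\kappa=5$. On $\{b_k=0\}$ we take
$t_1=y_k-2b_k$, and on a polar divisor contained in $\Delta$ we take
for $t_1$ its equation; in both cases $\kappa=1$.

Expand $\beta$ in powers of $\xi_1,\xi_2$:
\[
\beta=\sum_{\nu_1,\nu_2\ge-1}\beta_\nu,\qquad
\beta_\nu=\xi^\nu\left(\varphi_\nu\frac{d\xi_1}{\xi_1}
+\psi_\nu\frac{d\xi_2}{\xi_2}+\theta_\nu\right).
\]
The functions $\varphi_\nu,\psi_\nu$ and the forms $\theta_\nu$ involve
only the variables $t$, and become holomorphic when multiplied by
$t_1^\kappa$. By (\ref{E:tangent}) we have $\alpha\wedge d\beta_\nu=0$
for every $\nu$. Let $v$ and $c_\nu$ be as in (\ref{E:weights}), with
$\rho_k=\lambda_k$.

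Suppose that $\nu\ne0$. Contraction with $v$ shows that
$i_vd\beta_\nu$ is a multiple of $\alpha$. Cartan's formula
$c_\nu\beta_\nu=i_vd\beta_\nu+d\,i_v\beta_\nu$ then gives
\[
\beta_\nu=g_\nu\alpha+c_\nu^{-1}d\,i_v\beta_\nu,\qquad
g_\nu=c_\nu^{-1}(\nu_1\psi_\nu-\nu_2\varphi_\nu)\,\xi^\nu ,
\]
the value of $g_\nu$ being read from the coefficient of $d\xi_1$. For
$\nu=0$ put $g_0=\varphi_0/\lambda_1$. The form $d(\beta_0-g_0\alpha)$
does not involve $d\xi_1$ and its product with $\alpha$ is zero, so it
vanishes. Thus $g=\sum g_\nu$ makes $\beta-g\alpha$ closed, and $Hg$ is
a formal power series in $\xi_1,\xi_2$ with coefficients holomorphic in
$t$.

This solution is canonical. If $dg'\wedge\alpha=0$ then $v(g')=0$, so
$g'$ depends only on $t$ and is therefore constant. Thus $g$ is unique
up to an additive constant. At a general point of $K$, every closed
formal form with poles on $\xi_1\xi_2=0$ is the sum of an exact form
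and of $\rho'_1d\xi_1/\xi_1+\rho'_2d\xi_2/\xi_2$, where the constants
$\rho_k'$ do not depend on the coordinates. Our $g$ is the solution for
which $\beta-g\alpha$ has $\rho_1'=0$. Consequently the local series
$Hg$ glue to a formal function along $K^\circ$. Since $\alpha$ and
$\beta$ are invariant under the action of $\C^*$, this function is
homogeneous of degree $d+2$.

We claim that it belongs to $\Lambda$. Suppose that, after subtracting
an element of $\Lambda_{d+2}$, it vanishes to order $j$ along
$K^\circ$. Its leading term is $\sum_{|\nu|=j}u_\nu y^\nu$, where
$u_\nu$ is holomorphic on $K^\circ$ and homogeneous of degree
$d+2-\deg y^\nu$. By normality $u_\nu$ extends to $K$, and by
homogeneity it lies in $\Lambda/(y_1,y_2)$. A further subtraction
therefore raises the order of vanishing. Once $j>d+2$ all the $u_\nu$
have negative degree and are zero, so the remainder vanishes to every
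order. This proves the claim.

Hence $g$ is an element of degree zero of $\widetilde S[1/H]$, and
$\beta-g\alpha$ is closed. Both $\alpha$ and $\beta$ being
anti-invariant, we can replace $g$ by $(g+\overline g)/2$.
\end{proof}

\begin{lemma}\label{L:periods}
There are $\lambda'\in\C^4$ and an anti-invariant rational function $h$
on $X$, regular outside $\{H=0\}$, such that
\begin{equation}\label{E:decomp}
\beta=g\alpha+dh+\sum_{k=1}^4\lambda_k'\alpha_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda'_k$ be the residue of the closed form $\beta-g\alpha$
along $E_k$, and put $\theta=\beta-g\alpha-\sum\lambda_k'\alpha_k$.
This form is anti-invariant, so it has no residue along $R$, $E_k$ or
$\overline E_k$. Let $\rho_i$ be its residue along $D_i$, $i\in I$.

A general plane $\Pi$ is contained in $U$, and $W=\pi^{-1}(\Pi)$ is a
smooth projective surface. The residue theorem on $W$ gives
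\[
\sum_{i\in I}\rho_i\delta_i=0\ \text{ in }\ \HH^2(W,\C),\qquad
\text{where }\ \delta_i=[D_i-\overline D_i].
\]
Put $d_i=\deg f_i$. On $W$ we have
$D_i\cdot(D_j+\overline D_j)=d_id_j$. By Proposition \ref{P:generic},
$D_i\cdot D_j=0$ for $i\ne j$, and
$D_i\cdot\overline D_i=D_i\cdot R=md_i$. So
$\delta_i\cdot\delta_j=-2d_id_j$ for $i\neq j$, and
$\delta_i^2=2d_i^2-4md_i$. For real numbers $s_i$ it follows that
\[
\Big(\sum_{i\in I} s_i\delta_i\Big)^2=
-2\Big(\sum_{i\in I} s_id_i\Big)^2-4\sum_{i\in I}d_i(m-d_i)s_i^2 .
\]
Since $d_\infty=m$ and $d_i<m$ for $i\ne\infty$, this quadratic form is
negative definite. Thus the $\delta_i$ are linearly independent, and
all the $\rho_i$ vanish.

We have $\HH^1(W,\OO_W)=0$, so the first Betti number of $W$ is zero.
Therefore $\HH_1(W-\{H=0\},\C)$ is generated by small loops around the
components of $\{H=0\}$, and $\theta$ has no periods there. By
Zariski's theorem \cite[Chapter 4]{Dimca}, the fundamental group of
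$\Pi-\{wP=0\}$ maps onto that of $\PP^n-\{wP=0\}$. The same then holds
for the unramified double covers. So $\theta=dh$ on $X-\{H=0\}$. The
function $h$ is meromorphic at the general points of $\{H=0\}$, hence
rational. Adding a constant makes it anti-invariant.
\end{proof}

The next lemma is where condition (\ref{E:good}) enters. Equation
(\ref{E:unfold}) in its proof is the equation of first order unfoldings
studied by Suwa \cite{Suwa}.

\begin{lemma}\label{L:division}
There are a Zariski open cover $U=\bigcup U_\gamma$ and regular vector
fields $v_\gamma$ on $U_\gamma$ such that $h=\alpha(v_\gamma)$.
\end{lemma}

\begin{proof}
We first show that the poles of $h$ are at most simple.

Let $D$ be a polar divisor. Choose $k\in\{1,2\}$ with
$D\neq E_k,\overline E_k$. The ample divisor $E_k$ meets $D$ in
codimension two. By Proposition \ref{P:generic}, a general point of the
intersection is a crossing as in \S\ref{S:irr}, and the ratio of the
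residues is irrational. Contracting (\ref{E:decomp}) with the vector
field $v$ of \S\ref{S:irr}, we see that $\xi_1\xi_2\,v(h)$ is
holomorphic. By (\ref{E:weights}), so is $\xi_1\xi_2h$.

Next we consider $R$. Along the curve $R\cap W$ the form $\alpha$
defines a meromorphic section of the conormal bundle $\OO_R(-m)$, which
has degree $-2m^2$ on this curve. By (c), this section has a pole at
every point lying on a polar divisor. There are $2me_1>2m^2$ such
points on $E_1$ alone. So the section has a zero, at a point of $R$
outside the polar divisors. Near this point $\alpha=d(zy)$, where $y$
vanishes at the point but not identically on $R$. Suppose that
$h=cz^{-j}$ with $j\ge2$ and $c$ holomorphic. By (\ref{E:decomp}), the
form
\[
dh\wedge\alpha=z^{-j}\big((y\,dc+jc\,dy)\wedge dz+z\,dc\wedge dy\big)
\]
has at most a simple pole. Hence $cy^j$ is constant on $R$ near the
point. The constant is zero, so $c$ vanishes on $R$. Thus the pole of
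$h$ along $R$ is at most simple. (The divisor $R$ is irreducible,
because $\{w=0\}$ is smooth outside codimension three in $\PP^n$.)

It follows that $h_0=Hh$ is regular and invariant, that is,
$h_0\in S_{d+2}$. The form $\eta_1=\eta-\sum\lambda_k'H\alpha_k$ is
polynomial, and
\[
\eta_1=g\omega+H\,dh=g\omega+dh_0-h_0\frac{dH}H .
\]
Since $d\omega=\frac{dH}{H}\wedge\omega$, we obtain
\begin{equation}\label{E:unfold}
h_0\,d\omega=\omega\wedge(\eta_1-dh_0).
\end{equation}
By Proposition \ref{P:kupka}, at each point over $U$ some coefficient
of $d\omega$ is a unit. Therefore $h_0$ lies locally in the ideal
generated by the coefficients of $\omega$. In other words
$h_0=\omega(v_\gamma)$ for suitable local vector fields $v_\gamma$.
\end{proof}

It remains to glue the deformations defined by the $v_\gamma$. The
following statement plays the role of the division lemma of
\cite[\S3]{CP}. We write $\C[\ep]=\C[\ep]/(\ep^2)$ for the ring of dual
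numbers.

\begin{lemma}\label{L:glue}
There is a tangent vector $\zeta$ to $\mathcal P_\Sigma$ at $p$ such
that the derivative of $\alpha$ along $\zeta$, computed over
$\{wP\neq0\}$, is $dh$.
\end{lemma}

\begin{proof}
After refining the cover, we lift each $v_\gamma$ to a $\C^*$-invariant
vector field on the cone over $U_\gamma$, so that it acts on
homogeneous functions. The differences
$v_{\gamma\delta}=v_\gamma-v_\delta$ annihilate $\omega$. Hence they
are tangent to the invariant hypersurface $\{w=0\}$, they lift to
regular vector fields on the double cover, and the lifts are tangent to
all the polar divisors.

\smallskip
\noindent{\it The double cover.}
The regular functions $v_{\gamma\delta}(w)/w$ form a cocycle. By
(\ref{E:van}) it can be written as $c_\gamma-c_\delta$, and the
expressions $v_\gamma(w)-c_\gamma w$ glue to a polynomial
$w'\in S_{2m}$. Let $X_\ep$ be the double cover $z^2=w+\ep w'$ of
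$U\times\mathrm{Spec}\,\C[\ep]$. Over $U_\gamma$, the automorphism
$1+\ep v_\gamma$ of $\OO_U[\ep]$ extends to an isomorphism
\[
\Phi_\gamma:\OO_{X_U}[\ep]\longrightarrow\OO_{X_\ep},\qquad
z\mapsto(1+\ep c_\gamma/2)\,z .
\]
It commutes with the involutions, and
$\Phi_\delta^{-1}\Phi_\gamma=1+\ep v_{\gamma\delta}$. So for every
polar divisor $D$, the images of its ideal under the $\Phi_\gamma$ glue
and define a Cartier divisor $D_\ep$ on $X_\ep$.

The functions $v_{\gamma\delta}(\sigma_k)/\sigma_k$ also form a regular
cocycle. By (\ref{E:van2}) there are regular functions $u_{k\gamma}$ on
$\pi^{-1}(U_\gamma)$ such that
\begin{equation}\label{E:sigma}
\sigma_{k,\ep}=(1+\ep u_{k\gamma})\,\Phi_\gamma(\sigma_k)
\end{equation}
does not depend on $\gamma$. Similarly, by (\ref{E:van}), there are
polynomials $f_{i,\ep}=f_i+\ep f_i'$ which agree with
$\Phi_\gamma(f_i)$ up to units. The divisor $D_{i,\ep}$ projects
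isomorphically onto $\{f_{i,\ep}=0\}$. For $k=1,2$ the section
$\sigma_{k,\ep}$ is regular, so by (\ref{E:van}) it equals
$a_{k,\ep}+zb_{k,\ep}$ for polynomials lifting $a_k$ and $b_k$.

\smallskip
\noindent{\it The map to $\PP^1$.}
Put $\mathcal L_\ep=\OO(D_{\infty,\ep})$. By (\ref{E:push}), the
sections $1$ and $T$ form a basis of $\pi_*\mathcal L$. Thus
$\HH^1(X_U,\mathcal L)=0$, and $T$ lifts to a section $T_\ep$ of
$\mathcal L_\ep$. The sections $1$ and $T_\ep$ form a basis of
$\pi_*\mathcal L_\ep$. Multiplication by $z$ has trace zero, so
\[
z=B_\ep+A_\ep T_\ep,\qquad zT_\ep=-C_\ep-B_\ep T_\ep ,
\]
where, by (\ref{E:van}), $A_\ep,B_\ep,C_\ep$ are polynomials lifting
$A,B,C$. Hence $w+\ep w'=B_\ep^2-A_\ep C_\ep$, and $T_\ep$ is a root of
$Q_\ep=A_\ep T^2+2B_\ep T+C_\ep$.

For $0\le i\le r$ the function $T_\ep$ is regular on $D_{i,\ep}$. It is
equal there to a constant $\tau_{i,\ep}\in\C[\ep]$, because
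(\ref{E:van}) implies that $\HH^0(Z_i\cap U,\OO)=\C$.

For $k=3,4$, the difference $\sigma_{k,\ep}-G_k(T_\ep)$ is $\ep$ times
a section of $\mathcal L^{n-1}(m)$. By (\ref{E:push}) and
(\ref{E:van}), this section comes from an element of $S_m[T]$ of degree
at most $n-1$ in $T$. So $\sigma_{k,\ep}=G_{k,\ep}(T_\ep)$, where
$G_{k,\ep}$ lifts $G_k$ and has degree at most $n-1$ in $T$.

Now $Q_\ep(T_\ep)$, $\sigma_{3,\ep}$ and $\sigma_{4,\ep}$ vanish on
$D_{i,\ep}$ for $0\le i\le r$. Therefore
\begin{equation}\label{E:divides}
f_{i,\ep}\ \text{ divides }\ Q_\ep(\tau_{i,\ep}),\
G_{3,\ep}(\tau_{i,\ep})\ \text{ and }\ G_{4,\ep}(\tau_{i,\ep}).
\end{equation}
The quotients are regular on $U$, hence polynomials.

\smallskip
\noindent{\it The incidences.}
Let $J\in\Sigma$, and let $p_{J,\ep}$ be the $\C[\ep]$-point defined by
the $f_{j,\ep}$, $j\in J$. Evaluating the coefficients of $G_{3,\ep}$
at $p_{J,\ep}$ we get a polynomial in $T$ of degree at most $n-1$. By
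(\ref{E:divides}) it has the $n$ roots $\tau_{j,\ep}$, $j\in J$, whose
differences are units. So it is zero. In particular the product
\[
f_{0,\ep}\cdot\big(G_{3,\ep}(\tau_{0,\ep})/f_{0,\ep}\big)
\]
vanishes at $p_{J,\ep}$. The second factor is a unit there by Lemma
\ref{L:M}(2). Thus $f_{0,\ep}(p_{J,\ep})=0$.

We have shown that the deformed data satisfy (\ref{E:incidence}) and
the equations in (\ref{E:M}) over $\C[\ep]$. The latter have constant
rank on $\mathcal B_\Sigma$. So, with $\lambda$ kept fixed, the
deformed data define a tangent vector $\zeta$ to $\mathcal P_\Sigma$.

\smallskip
\noindent{\it The derivative of $\alpha$.}
Over $\{w\ne0\}$ the cover is unramified, and $X_\ep$ is canonically
the trivial deformation. With this identification
$\Phi_\gamma=1+\ep v_\gamma$, and (\ref{E:sigma}) reads
\[
\sigma_{k,\ep}=(1+\ep s_k)\,\sigma_k,\qquad
s_k=\frac{v_\gamma(\sigma_k)}{\sigma_k}+u_{k\gamma}.
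\]
The derivative of $\alpha$ along $\zeta$ is $dh'$, where
\[
h'=\sum_k\lambda_k(s_k-\overline s_k)=\alpha(v_\gamma)
+\sum_k\lambda_k(u_{k\gamma}-\overline u_{k\gamma}).
\]
Since $\alpha(v_\gamma)=h$, the difference $h'-h$ is regular on all of
$X_U$. It is constant by (\ref{E:van2}), and it is anti-invariant.
Hence $h'=h$.
\end{proof}

\section{Stability of the Foliations Associated to Hypergraphs}

Let $\mathcal C_\Sigma$ be the closure in $\mathscr F(n,d)$ of the set
of classes $[\Psi(p)]$, $p\in\mathcal P^\circ_\Sigma$. It is
irreducible and unirational.

\begin{proof}[\bf Proof of Theorem \ref{T:stable}]
Let $p$ be generic, $\omega=\Psi(p)$ and $\eta\in T_\omega$. By Lemma
\ref{L:periods},
\[
\eta=g\omega+H\,dh+\sum_k\lambda_k'H\alpha_k .
\]
The forms $H\alpha_k$ are the derivatives of $\Psi$ with respect to the
$\lambda_k$. So they belong to the image of $d\Psi(p)$, and so does
$\omega$. If $\zeta$ is given by Lemma \ref{L:glue}, then
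$d\Psi(p)\zeta-H\,dh$ is a rational function times $\omega$. Hence the
polynomial form
\[
\eta-d\Psi(p)\zeta-\sum_k\lambda_k'H\alpha_k
\]
is a rational function times $\omega$. This function has degree zero,
and it has no poles because $\mathrm{sing}(\omega)$ has codimension
two. So it is constant, and $d\Psi(p)$ maps onto $T_\omega$.

Since $\mathcal P_\Sigma$ is smooth, the image of $\Psi$ has dimension
at least the rank of $d\Psi(p)$, which is $\dim T_\omega$. It follows
that the scheme $\mathscr F(n,d)$ is smooth at $[\omega]$, and that
$\mathcal C_\Sigma$ is the irreducible component through this point.

Isomorphic hypergraphs clearly give the same component. Suppose,
conversely, that $\mathcal C_\Sigma=\mathcal C_{\Sigma'}$. The image of
$\mathcal P^\circ_{\Sigma'}$ contains a dense open subset of this
component, and generic parameters are Zariski dense in
$\mathcal P_\Sigma$. So a generic $p\in\mathcal P^\circ_\Sigma$ and
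some $p'\in\mathcal P^\circ_{\Sigma'}$ define the same class
$[\omega]$. We mark with a prime the objects attached to $p'$.

Both $\omega/H$ and $\omega/H'$ are closed. Therefore
\[
\left(\frac{H}{H'}\right)^2=\frac{wP^2}{w'P'^2}
\]
is a rational first integral of $\omega$. It is constant by
\S\ref{S:irr}, applied at a general point of $E_1\cap E_2$. Since $w$
and $w'$ are square-free, $P$ and $P'$ are proportional.

By Table \ref{table}, the linear factors of $P$ are $f_1,\ldots,f_r$,
and its only irreducible factor of degree $\mu$ is $f_0$. The same
holds for $P'$. Finally, $J\in\Sigma$ if and only if $f_0(p_J)=0$. Thus
the permutation which matches the linear factors of $P$ and $P'$ takes
$\Sigma$ to $\Sigma'$.
\end{proof}

\section{Two Applications}

\subsection{The Number of Components}

\begin{proof}[\bf Proof of Theorem \ref{T:growth}]
Let $m\in\{2r,2r+1\}$ have the parity of $d$, and put $\mu=m-r$. The
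definition of $r$ gives $(2n+7)m+4\le d+2$. So $d+2-(2n+3)m$ is even
and at least $4(m+1)$, and we can write it as $2(e_1+e_2)$ with
$e_1,e_2>m$. There are $2^{\binom rn}$ hypergraphs on $r$ vertices
which are $n$-uniform, and each isomorphism class contains at most $r!$
of them. The lower bound now follows from Theorem \ref{T:stable}.

The upper bound is standard. The space $\mathscr F(n,d)$ is open in an
intersection of quadrics in $\PP^{M-1}$, where
\[
M=\dim\HH^0(\PP^n,\Omega^1_{\PP^n}(d+2))=(d+1)\binom{n+d+1}{n-1}.
\]
To a closed subset of $\PP^{M-1}$ attach the sum of
$2^{\dim V}\deg V$ over its irreducible components $V$. By B\'ezout's
theorem this sum does not increase when the subset is intersected with
a quadric. It equals $2^{M-1}$ for the whole space, so
$N(n,d)\le2^{M-1}$.

For fixed $n$, both $\binom rn$ and $M$ are asymptotic to positive
multiples of $d^n$, while $\log r!=O(d\log d)$. This gives the last
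assertion.
\end{proof}

Corollary \ref{C:dim} follows, since for large $d$ the logarithm of
$N(n+1,d)/N(n,d)$ is at least $c_{n+1}d^{n+1}-C_nd^n$.

\subsection{The Transverse Structure}

\begin{proof}[\bf Proof of Theorem \ref{T:type}]
A very general element of $\mathcal C_\Sigma$ comes from a generic
parameter. Indeed, $\Psi$ sends a generic parameter to a foliation with
a singular point of irrational type, so, as in the previous section,
this foliation determines $\alpha$ up to a constant. The residues of
$\alpha$ span a space of dimension four over $\mathbb Q$. Hence no
non-generic parameter in $\mathcal P^\circ_\Sigma$ defines the same
foliation, and none of the countably many hypersurfaces of non-generic
parameters dominates $\mathcal C_\Sigma$.

So let the parameter be generic. The foliation is defined by $\alpha$.
If $\omega/F$ were closed for a homogeneous rational function $F$ of
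degree $d+2$, then $wP^2/F^2$ would be a first integral, hence
constant. This is impossible, because $w$ is not a square.

Put $F_k=\sigma_k/\overline\sigma_k$. The function $F_3$ is not
constant, and the differentials of $F_1$ and $F_2$ at a point outside
$R$ can be prescribed at will. Shrinking $\mathcal P^\circ_\Sigma$ from
the start, we may thus assume that $dF_1\wedge dF_2\wedge dF_3\neq0$.

Suppose that the foliation is a pull-back under a dominant rational map
$\phi$ to a surface. Take an irreducible curve in a general fiber of
$\phi\circ\pi$, not contained in $\{H=0\}$. On its normalization we
have $\sum\lambda_k\,d\log F_k=0$. The $\lambda_k$ are independent over
$\mathbb Q$, so taking residues we see that the $F_k$ have neither
zeros nor poles there. Hence the $F_k$ are locally constant on the
general fibers, which have codimension two. This contradicts
$dF_1\wedge dF_2\wedge dF_3\neq0$.
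\end{proof}

The two constants furnished by Theorem \ref{T:growth} are far apart,
and we do not know whether $d^{-n}\log N(n,d)$ has a limit. Our
arguments are also confined to codimension one. B\'ezout's bound has
the same order for foliations of any codimension $q\le n-2$, and it is
natural to ask whether it is attained there as well.

\end{document}
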